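\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\IF}{\mathbb{F}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
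\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\begin{document}

\title{Symplectic Galois Groups and Quaternions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the simple group $\PSp_{2g}(p)$ is the Galois group of a regular
extension of $\IQ(t)$, for every $g\ge3$ and every odd prime $p$. The
extensions are built from an elliptic surface and the quaternion group of order
eight, by changing the rank of a linear system. The same method realises every
finite simple classical group of odd characteristic whose dimension is large
compared with the size of its field.

\medskip\noindent
R{\tiny\'ESUM\'E}.\quad
Nous montrons que le groupe simple $\PSp_{2g}(p)$ est le groupe de Galois d'une
extension r\'eguli\`ere de $\IQ(t)$, pour tout $g\ge3$ et tout nombre premier
impair $p$. Ces extensions sont construites \`a partir d'une surface elliptique
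et du groupe des quaternions. La m\^eme m\'ethode r\'ealise tout groupe simple
classique fini de caract\'eristique impaire dont la dimension est grande devant
le cardinal du corps.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the inverse Galois problem for the finite simple groups of
Lie type. A finite group is said to \emph{occur regularly} if it is the Galois
group of an extension of $\IQ(t)$ in which $\IQ$ is algebraically closed. By
Hilbert's irreducibility theorem it is then a Galois group over $\IQ$. We will
mainly study the symplectic groups over prime fields.

The method has a parallel in the theory of Painlev\'e equations. Boalch \cite{Bo03}
found that the braid group action on rank two Fuchsian systems may also be
realised on rank three systems with monodromies $1+e_i\otimes\alpha_i$. A finite
complex reflection group on one side then yields, on the other side, a finite
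braid group orbit for which there is no visible reason. This change of rank
turned out to be an instance of Katz's middle convolution
\cite{Bo05,DR07,Ka96}. We will use convolution in a similar way, with the Galois group of
$\IQ$ acting alongside the braid group: the arithmetic is arranged on a small
system, built from a finite group, and is then transported to a system of a
different rank.

The usual source of symplectic Galois groups is the $p$-torsion of a family of
abelian varieties. Because of the Weil pairing the Galois group then acts by
similitudes, with the cyclotomic character as multiplier, and one obtains
$\mathrm{PGSp}_{2g}(p)$ instead of the simple group $\PSp_{2g}(p)$. Shih
\cite{Sh} removed the multiplier for $g=1$ under a congruence condition on $p$,
and rigidity methods do so for higher $g$, again under congruence conditions
(see \cite{MM}). V\"olklein \cite{Vo92,Vo01} and Dettweiler--Reiter \cite{DR00}
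introduced convolution into this subject and realised many classical groups,
including symplectic ones, when the rank is large compared with the size of the
field. Automorphic methods \cite{KLS,ADSW} give symplectic groups or their
similitude groups for certain sets of finite fields. Results for \emph{all}
$p\ge5$ were obtained by Zywina, who realised $\PSL_2(p)$ over $\IQ$ \cite{Zy1},
and the orthogonal groups $\Omega_{2k+1}(p)$ and $\mathrm P\Omega^+_{4k}(p)$ for
$k\ge2$ \cite{Zy2}. These include $\PSp_4(p)\cong\Omega_5(p)$. To our knowledge
there was no $g\ge3$ for which $\PSp_{2g}(p)$ was known to be a Galois group
over $\IQ$ for all $p$. Our main result is:

\begin{thmA}
For every $g\ge3$ and every odd prime $p$, the group $\PSp_{2g}(p)$ occurs
regularly.
\end{thmA}

Together with Zywina's theorems this shows that $\PSp_{2g}(p)$ is a Galois group
over $\IQ$ for all $g\ge1$ and all primes $p\ge5$.

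The idea is as follows. Taking the cohomology of a curve with coefficients in
the $p$-torsion of an elliptic curve cancels the cyclotomic multiplier, but it
turns the alternating form into a symmetric one. This is how Zywina obtains
orthogonal groups. We first tensor the coefficients with a two-dimensional
representation of the quaternion group $Q_8$, which lies in $\SL_2(p)$ for every
odd $p$. This reverses the symmetry a second time and introduces no multiplier.
(The rule that the symmetry is reversed by cohomology is classical, see
\cite{Ka02}.)

The same construction also applies over other finite fields:

\begin{thmB}
Let $q$ be an odd prime power and $n\ge80q$. Then $\SL_n(q)$ and $\SU_n(q)$
occur regularly. So do $\Omega_n(q)$ if $n$ is odd, and $\Sp_n(q)$,
$\Omega^+_n(q)$, $\Omega^-_n(q)$ if $n$ is even. If $q$ is prime then $\Sp_n(q)$
occurs regularly for all even $n\ge90$.
\end{thmB}

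Thus for each odd $q$, all but finitely many simple groups of Lie type over
$\IF_q$ are Galois groups over $\IQ$. Parts of Theorem B were known, with better
constants: several series are treated in \cite{DR00,MM,Zy2}, and $\SL_n(q)$ for
$q>3$ in \cite{DRSL}. What appears to be new is that every type and every large
dimension is covered, in particular for the unitary and the even-dimensional
orthogonal groups, and that the last bound is independent of $q$. We do not
treat characteristic two.

Section 2 describes the change of rank. Section 3 computes the braid group
action for the systems needed in Theorem A, and Section 4 completes its proof.
Section 5 writes out the case $g=3$, and Section 6 proves Theorem B.

\section{The convolved systems}

This section is a self-contained account of the case we need of middle
convolution, which is due to Katz \cite{Ka96} and, in matrix form, to
Dettweiler--Reiter \cite{DR00,DR07}.

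Let $F$ be a finite field of odd characteristic $p$, and $V$ a vector space over
$F$ of dimension $r\ge2$. Choose $A_1,\dots,A_s\in\GL(V)$, put
$A=A_1\cdots A_s$, and assume
\begin{equation}\label{hyp}
V\text{ is absolutely irreducible, and $-1$ is not an eigenvalue of }A.
\end{equation}
Let $E_k=(A_k-1)V$ and $E=E_1\oplus\dots\oplus E_s$. Define $T_k\in\GL(E)$ to
change only the $k$th component of $e=(e_1,\dots,e_s)$, by the rule
\begin{equation}\label{Tk}
(T_ke)_k=-A_ke_k+(A_k-1)\Bigl(\sum_{j>k}e_j-\sum_{j<k}e_j\Bigr).
\end{equation}
So $T_k$ acts as $-A_k$ on $E_k$ and trivially on $E/E_k$. These are block
versions of the pseudo-reflections of \cite{Bo03}. Let $G$ be the group they
generate.

\begin{lem}\label{lem irr}
$G$ acts absolutely irreducibly on $E$, with no non-zero fixed vector. If $A=1$
then $-T_1\cdots T_s$ is unipotent.
\end{lem}

\begin{proof}
Write $\Sigma e=\sum e_k\in V$. Given $e$, put $d=e+T_1\cdots T_se$ and
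$z_k=\sum_{j\ge k}d_j-\Sigma e$. Formula \eqref{Tk} gives $d_k=(A_k-1)z_{k+1}$,
that is $z_k=A_kz_{k+1}$, and $z_{s+1}=-\Sigma e$. Hence $d=0$ whenever
$\Sigma e=0$, and in general
\begin{equation}\label{sig}
\Sigma d=(1-A)\Sigma e.
\end{equation}
If $A=1$ this shows $(1+T_1\cdots T_s)^2=0$. If $e$ is fixed by $G$ then $d=2e$,
so $(1+A)\Sigma e=0$. Then $\Sigma e=0$ and $e=0$.

Now extend scalars, let $E'\ne0$ be an invariant subspace, and put
$E'_k=E'\cap E_k$. Since $(T_k-1)E'\subset E'_k$, some $E'_k$ is non-zero. By
\eqref{Tk} we have $(A_k-1)E'_j\subset E'_k$ for all $j,k$. So the sum of the
$E_j'$ inside $V$ is invariant, hence equal to $V$. Therefore $E'_k=E_k$ for all
$k$.
\end{proof}

Suppose the $A_k$ preserve a non-degenerate form on $V$ with
$\la a,b\ra=\epsilon\la b,a\ra$. Define a non-degenerate bilinear form $S_k$ on
$E_k$ by $S_k((A_k-1)a,f)=\la a,f\ra$. On $E$ put
$$S(e,f)=\sum_kS_k(e_k,f_k)+\sum_{i<j}\la e_i,f_j\ra,\qquad
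(e,f)=S(e,f)-\epsilon S(f,e).$$

\begin{lem}\label{lem form}
The form $(\ ,\ )$ is non-degenerate and $G$-invariant, and
\begin{equation}\label{wall}
S_k((1-T_k)e,f)=(e,f)\qquad\text{for }e\in E,\ f\in E_k.
\end{equation}
If $\epsilon=-1$ then the spinor norm of $T_k$ is $\det S_k$. If moreover $A=1$
and $\dim E$ is even, then $\det(\ ,\ )=\prod_k\det S_k$ modulo squares.
\end{lem}

\begin{proof}
The definition gives $S_k(A_ke,f)=-\epsilon S_k(f,e)$ for $e,f\in E_k$, and then
\eqref{wall} follows from \eqref{Tk}. For $e,f\in E$ put $e'=(1-T_k)e$ and
$f'=(1-T_k)f$. By \eqref{wall},
$$(T_ke,T_kf)-(e,f)=-S_k(e',f')+\epsilon S_k(f',e')+(e',f')=0.$$
The form is non-zero by \eqref{wall}, so it is non-degenerate by Lemma
\ref{lem irr}.

Thus $(1-T_k)E=E_k$, and \eqref{wall} says that $S_k$ is the Wall form of $T_k$.
The determinant of the Wall form is the spinor norm \cite[Ch.~11]{Ta}. Finally,
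unipotent elements have odd order and so have trivial spinor norm, while in even
dimension the spinor norm of $-1$ is $\det(\ ,\ )$. The last claim now follows
from Lemma \ref{lem irr}.
\end{proof}

For a non-zero function $f$ let $\kappa(f)$ be the rank one local system defined
by $\sqrt f$. For a local system $\cF$ on an open set of $\IP^1$, with inclusion
$\jmath$, write
$$H(\cF)=H^1(\IP^1,\jmath_*\cF)=\mathrm{Im}(H^1_c(\cF)\to H^1(\cF)).$$
Let $\cN$ be the local system on $\IC\setminus\{x_1,\dots,x_s\}$ with monodromy
$A_k$ along standard loops $\ga_k$ around the $x_k$.

\begin{lem}\label{lem mono}
As $t$ varies in $\IC\setminus\{x_1,\dots,x_s\}$, the spaces
$H(\cN\otimes\kappa(x-t))$ form a local system with monodromy isomorphic to
$(E;T_1,\dots,T_s)$.
\end{lem}

\begin{proof}
Let $\delta$ be a further standard loop, around $t$; it acts on $V$ as $-1$. A
class in $H^1$ has a unique cocycle $c$ with $c(\delta)=0$. By \eqref{hyp} there
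is no condition at infinity, so the class lies in $H$ exactly when each
$e_k=c(\ga_k)$ lies in $E_k$. This identifies $H$ with $E$.

The pure braid which takes $t$ around $x_k$ fixes $\ga_j$ for $j<k$. It
conjugates $\ga_j$ by $\ga_k\delta\ga_k^{-1}\delta^{-1}$ for $j>k$, and it
conjugates $\ga_k$ and $\delta$ by $\ga_k\delta$. Apply this to $c$ and add the
coboundary of $e_k$, to restore $c(\delta)=0$. Then $e_k$ becomes $-A_ke_k$, and
$e_j$ becomes $e_j\pm(A_j-1)e_k$, with the sign of $k-j$. This map is
$1+M\pi_k$, where $\pi_k$ is the projection to $E_k$ and $M=\sum_j(T_j-1)$. Now
$T_k=1+\pi_kM$, and $M$ is invertible because $G$ has no fixed vector. Hence
$1+M\pi_k=MT_kM^{-1}$.
\end{proof}

We will use two standard facts from \'etale cohomology. Let $B$ be a smooth
variety over $\IQ$, and $\cF$ a local system on the complement in $\IP^1\times B$
of a divisor which is finite \'etale over $B$. Then the spaces $H(\cF_b)$ form a
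local system on $B$. Secondly, a perfect pairing $\cF\times\cF'\to F(1)$ induces
a perfect pairing
\begin{equation}\label{cup}
H(\cF)\times H(\cF')\to H^2(\IP^1,F(1))=F,
\end{equation}
which is invariant under the arithmetic fundamental group of $B$. When
$\cF'=\cF$ it has the opposite symmetry to the given pairing.

\section{Braid group actions}

In Sections 3--5 we take $F=\IF_p$. Choose $a,b\in F$ with $a^2+b^2=-1$. The
matrices
$$\mathbf i=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\mathbf j=\begin{pmatrix}a&b\\b&-a\end{pmatrix}$$
generate an absolutely irreducible subgroup $Q_8\subset\SL_2(p)$. Let $\cQ$ be
the local system on $\IC\setminus\{0,1\}$ with monodromy $\mathbf i$ at $0$ and
$\mathbf j$ at $1$.

The elliptic curve
$$Y^2=Z(Z^2+2Z+\lambda)$$
has discriminant $64\lambda^2(1-\lambda)$. Its singular fibres have types
$\mathrm I_2$, $\mathrm I_1$, $\mathrm{III}^*$ at $\lambda=0,1,\infty$. Fix
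$g\ge3$ and write $g=3+2h$ or $g=4+2h$. Substitute
$$\lambda=1/x\quad(g\text{ odd}),\qquad\lambda=(2-x)/x\quad(g\text{ even}),$$
and let $\cE$ be the local system of $p$-torsion points on the $x$-line. Its
monodromy $v$ at $x=0$ satisfies $v^2=-1$. Its monodromy $u$ at $x=1$ is a
transvection. So is $vu$, the inverse of the monodromy at the third singular
point, which is $\infty$ or $2$. Since $v$ has trace zero, the transvections $u$
and $vu$ have different axes. Hence $v$ moves the axis of $u$, and $u$ and
$vuv^{-1}$ generate $\SL_2(p)$.

Put $R(x)=(x-3)(x-4)\cdots(x-h-2)$, a product of $h$ factors, and
$$\cN=\cE\otimes\cQ\otimes\kappa(R).$$
This has rank four and carries a symmetric form. Its local monodromies are
listed in Table \ref{tab1}. We number the points in the order shown, so that
$A_1=v\otimes\mathbf i$ and $A_2=u\otimes\mathbf j$.

\begin{table}[h]
\begin{tabular}{|c|c|c|}\hline
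Point & $A_k$ & $\dim E_k$\\ \hline\hline
$0$ & $v\otimes\mathbf i$ & $2$\\ \hline
$1$ & $u\otimes\mathbf j$ & $4$\\ \hline
$2$ (only for $g$ even) & $(vu)^{-1}\otimes1$ & $2$\\ \hline
$3,\dots,h+2$ & $-1$ & $4$\\ \hline
\end{tabular}
\vspace{0.2cm}
\caption{Local monodromy of the rank four system.}\label{tab1}
\end{table}

The group $\la A_1,A_2\ra$ contains $A_2^4=u^4\otimes1$ and its conjugate by
$A_1$, so it contains $\SL_2(p)\otimes1$. An invariant subspace therefore has
the form $F^2\otimes V'$ with $V'$ stable under $\mathbf i$ and $\mathbf j$, and
this remains so after extending scalars. Hence $\la A_1,A_2\ra$ is absolutely
irreducible. Both $A_1A_2$ and $A$ have the form
$\pm(\text{unipotent})\otimes\mathbf{ij}$, with eigenvalues $\pm\sqrt{-1}$. So
\eqref{hyp} holds for the whole tuple and also for the pair $(A_1,A_2)$.

By Section 2, $E$ is a symplectic space of dimension $2g$. The subspace
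$E'=E_1\oplus E_2$ is the space attached to the pair $(A_1,A_2)$, so it is
non-degenerate of dimension six. The group $G'=\la T_1,T_2\ra$ acts absolutely
irreducibly on $E'$, and by \eqref{wall} it acts trivially on $E'^\perp$.

\begin{lem}\label{lem six}
$G'=\Sp(E')$.
\end{lem}

\begin{proof}
Since $A_1$ acts as $-1$ on $E_1$, the element $T_1$ has order $p$, with
$(T_1-1)^2=0$ and $T_1-1$ of rank two. The element $T_2$ acts as
$-u\otimes\mathbf j$ on $E_2$ and trivially on $E'/E_2$. So on $E'$ it has trace
$2$, and its image in $\PSp_6(p)$ has order $4p$.

By \cite[Tables 8.28, 8.29]{BHR}, an absolutely irreducible proper subgroup of
$\Sp_6(p)$ is of one of three kinds.

(i) It permutes transitively the summands of a direct sum decomposition over
$\overline F$. (This covers the subgroups of $\Sp_2(p)\wr S_3$, $\GL_3(p).2$,
$\Sp_2(p^3).3$ and $\GU_3(p).2$.) If $T_1$ moved a summand containing $e\ne0$,
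then $e,T_1e,T_1^2e$ would be independent, as $p\ge3$. This contradicts
$(T_1-1)^2=0$. So $T_2$ alone would permute the summands transitively, and would
have trace zero, which is false.

(ii) It lies in the tensor product $\Sp_2(p)\circ\mathrm O_3(p)$. Then
$T_1=g_1\otimes g_2$ with $g_1,g_2$ unipotent. If $g_1\ne1$ then $T_1-1$ has
rank at least three. If $g_1=1$ then $g_2-1$ has rank one, but an orthogonal
group in odd characteristic contains no transvection.

(iii) Its projective image lies in one of $S_5$, $\mathrm{PGL}_2(7)$,
$\PSL_2(13)$, $\PSL_2(p)$ or, for $p\ne3$ only, $\mathrm{PSU}_3(3).2$ or $J_2$.
None of these has an element of order $4p$.
\end{proof}

\begin{lem}\label{lem all}
$G=\Sp(E)$.
\end{lem}

\begin{proof}
Let $\Delta$ be the set of $e\ne0$ such that the transvection
$f\mapsto f+(f,e)e$ lies in $G$. Join two elements of $\Delta$ when they are not
orthogonal. The set $\Delta$ is $G$-stable, so it spans $E$. Hence $E$ is the
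orthogonal direct sum of the spans of the connected components, and $G$ permutes
these spans transitively. By Lemma \ref{lem six} one of them contains $E'$, so
all have dimension at least six. Each $T_k-1$ has rank at most four, so no $T_k$
can move one of them. Thus $\Delta$ is connected.

It follows that the transvections in $G$ generate an irreducible group. By
McLaughlin's theorem \cite{McL}, for $p$ odd the only irreducible subgroup of
$\Sp_{2g}(p)$ generated by transvections is $\Sp_{2g}(p)$ itself.
\end{proof}

\section{Galois actions}

The systems $\cE$ and $\kappa(R)$ are defined over $\IQ$, and $\cE$ carries the
Weil pairing $\cE\times\cE\to F(1)$. We do not need $\cQ$ to descend to $\IQ$;
two copies of it will do.

Take a rational base point on $\IP^1\setminus\{0,1,\infty\}$, so that the
arithmetic fundamental group is $\Pi\rtimes\Gamma_\IQ$, with $\Pi$ the geometric
one and $\Gamma_\IQ$ the absolute Galois group. Let $\rho:\Pi\to Q_8$ be the
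monodromy of $\cQ$.

\begin{lem}\label{lem H}
For each $\sigma\in\Gamma_\IQ$ there is $M_\sigma\in Q_8$, unique up to sign,
with $\rho(\sigma\ga\sigma^{-1})=M_\sigma\rho(\ga)M_\sigma^{-1}$ for all
$\ga\in\Pi$. The formula
$$\ga\sigma\mapsto\rho(\ga)M_\sigma\otimes M_\sigma$$
defines a local system $\cH$ over $\IQ$, with an invariant symmetric form
$\cH\times\cH\to F$.
\end{lem}

\begin{proof}
Modulo $\pm1$, the map $\rho$ is the monodromy of the abelian extension
$\IQ(\sqrt x,\sqrt{x-1})$ of $\IQ(x)$. Hence $\ga\mapsto\rho(\sigma\ga\sigma^{-1})$
agrees with $\rho$ modulo $\pm1$, and sends the two generators of $\Pi$ to
$\pm\mathbf i$ and $\pm\mathbf j$. These four possibilities are the four
conjugates of $\rho$ under $Q_8/\pm1$. This gives $M_\sigma$, and uniqueness
gives $M_{\sigma\tau}=\pm M_\sigma M_\tau$. The signs cancel in the tensor
product, so the formula defines a representation. Both factors lie in $\SL_2(p)$,
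so it preserves the product of the two alternating forms.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $B$ be the $t$-line over $\IQ$ with the points of Table \ref{tab1} and
$\infty$ removed. The spaces
$$H\bigl(\cE\otimes\cH\otimes\kappa(R)\otimes\kappa(x-t)\bigr)$$
form a local system on $B$. The coefficients have an alternating pairing with
values in $F(1)$. So by \eqref{cup} the arithmetic group $\pi_1(B)$ preserves a
non-degenerate symmetric form on a fibre.

Geometrically $\cH=\cQ\otimes F^2$. By Lemma \ref{lem mono} the fibre is thus
$E\otimes F^2$, and the geometric fundamental group acts through
$G\otimes1=\Sp(E)\otimes1$. The symmetric form is the product of the cup product
on $E$ and the alternating form on $F^2$. The cup product on $E$ is
$G$-invariant, so it is proportional to $(\ ,\ )$.

The algebra $\End(F^2)$ acts on $\cH$ by geometric endomorphisms, and
$\sigma\in\Gamma_\IQ$ acts on this algebra through conjugation by $M_\sigma$. By
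functoriality, an element $\ga\in\pi_1(B)$ lying over $\sigma$ acts on
$E\otimes F^2$ as $g_\ga\otimes M_\sigma$, for some $g_\ga\in\GL(E)$ defined up
to sign. This map preserves the symmetric form, and $\det M_\sigma=1$. Hence
$g_\ga\in\Sp(E)$.

So $\ga\mapsto\pm g_\ga$ is a homomorphism $\pi_1(B)\to\PSp_{2g}(p)$. By Lemma
\ref{lem all} it is already surjective on the geometric fundamental group. Its
kernel therefore defines a regular extension of $\IQ(t)$ with group
$\PSp_{2g}(p)$.
\end{proof}

\section{An example}

For $g=3$ the extension has just three branch points, $t=0,1,\infty$. Up to
conjugacy we may take
$$v=\begin{pmatrix}1&-1\\2&-1\end{pmatrix},\qquad
u=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
The space $E_1$ is the $(-1)$-eigenspace of $v\otimes\mathbf i$, and $E_2=V$. On
$E_1\oplus E_2$ the monodromy is
$$T_1=\begin{pmatrix}1&v\otimes\mathbf i-1\\0&1\end{pmatrix},\qquad
T_2=\begin{pmatrix}1&0\\1-u\otimes\mathbf j&-u\otimes\mathbf j\end{pmatrix}.$$
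By the proof of Lemma \ref{lem irr}, the product $T_1T_2$ acts as $-1$ on the
plane $\ker\Sigma$ and as $-vu\otimes\mathbf{ij}$ on the quotient. So for every
odd $p$ we obtain a Galois cover of $\IP^1$ over $\IQ$, with group $\PSp_6(p)$
and ramification indices $(p,4p,4p)$.

\begin{rmk}
Each of the three conjugacy classes is stable under the full group of
similitudes. Conjugating by a similitude with non-square multiplier therefore
gives a second generating triple in the same classes, not conjugate to the first
in $\PSp_6(p)$. So the usual rigidity criterion does not apply here. Section 4
shows that the Galois group does not exchange the two triples.
\end{rmk}

\section{Other classical groups}

Now let $F=\IF_q$, or $F=\IF_{q^2}$ in the unitary case. Let $I$ be one of
$\GL_n(q)$, $\GU_n(q)$, $\Sp_n(q)$ or an orthogonal group of dimension $n$ over
$\IF_q$. Let $\Omega$ be its commutator subgroup, which is the group we wish to
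realise. We use families of quadratic twists, as in \cite{Ka02,Ha,Zy2}.

Let $D\subset\IA^1_\IQ$ be a reduced divisor of degree $d$. Let $\cM$ be a local
system of rank $r\in\{2,4\}$ on $\IP^1_\IQ\setminus D$, with absolutely
irreducible geometric monodromy. The \emph{drop} at a point of $D$ is the
codimension of the invariants of the local monodromy; let $d_\cM$ be the sum of
the drops. Let $B$ be the space of square-free binary forms $P$ of degree $2h$
with no zero on $D$. The spaces $H(\cM\otimes\kappa(P))$ form a local system
$\cW$ on $B$, of rank
\begin{equation}\label{rank}
n=d_\cM+r(2h-2).
\end{equation}
We assume
\begin{equation}\label{big}
n>2rd\qquad\text{and}\qquad n>64.
\end{equation}

Fix a general polynomial $P_1$ of degree $2h-2$, and restrict $\cW$ to the line
of forms $P=(x-t)P_1(x)$, which have one zero at infinity. Section 2 then applies
to $\cN=\cM\otimes\kappa(P_1)$, with $A=1$. All but at most $d$ of the $A_k$ are
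equal to $-1$, and for those $T_k\ne1$ and $(T_k-1)^2=0$. For $y\in D$ we write
$T_y$ for the corresponding generator.

\begin{lem}\label{lem GS}
$G$ has a normal subgroup $\Omega'$ which is conjugate over $\overline F$ to
$\SL_n(q')$, $\SU_n(q')$, $\Sp_n(q')$ or $\Omega^{(\pm)}_n(q')$, for some power
$q'$ of $p$. The eigenvalues of each $T_k$ are permuted by $a\mapsto a^{-q'}$ in
the unitary case and by $a\mapsto a^{q'}$ in the others. In the symplectic and
orthogonal cases they are also permuted by $a\mapsto a^{-1}$.
\end{lem}

\begin{proof}
We use the following result of Guralnick--Saxl \cite[Theorem 7.1]{GS}. Let
$n>10$, and let $G\subset\GL_n(\overline F)$ be finite and irreducible. Suppose
$G$ preserves no direct sum or tensor product decomposition, even up to
permuting the pieces. Suppose also that some non-scalar element has an
eigenspace of codimension less than $\sqrt n/2$. Then $G$ has a normal subgroup
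which is either classical in its natural representation, or alternating of
degree $n+1$ or $n+2$ on its deleted permutation module.

Each $T_k-1$ has rank at most $4<\sqrt n/2$. Direct sums are excluded by an
argument of Hall \cite{Ha}. Suppose $G$ permutes $b\ge2$ summands transitively.
The $T_k$ with $(T_k-1)^2=0$ move none of them, as in Lemma \ref{lem six}. If
$T_k$ has $c_k$ cycles on the summands then $T_k-1$ has rank at least
$(b-c_k)n/b$, and transitivity gives $\sum(b-c_k)\ge b-1$. So
$rd\ge(b-1)n/b\ge n/2$, contrary to \eqref{big}.

Next suppose $G$ preserves a tensor decomposition. If $T_k$ moved a factor,
choose $g$ acting on that factor alone, with distinct eigenvalues. The
commutator of $T_k$ and $g$ would have all eigenspaces of dimension at most
$n/2$, yet it fixes a subspace of codimension at most $8$. So we may assume there
are two factors, each preserved, the first of dimension at least $\sqrt n>4$. An
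element which is non-scalar on the second factor has all eigenspaces of
codimension at least $\sqrt n$. So every $T_k$ is scalar on the second factor,
contradicting irreducibility.

In the alternating case, a generator $T$ with $(T-1)^2=0$ would act as a
permutation of order $p$. Let $\varepsilon_1,\varepsilon_2,\dots$ be the permuted
basis, with $\varepsilon_2=T\varepsilon_1\ne\varepsilon_1$. Choose
$\varepsilon_j$ outside this cycle if possible, and $j=2$ otherwise. Then
$(T-1)^2(\varepsilon_1-\varepsilon_j)$ has between one and six non-zero
coordinates, so it is non-zero in the deleted module. This is a contradiction.

Finally, each map in the statement comes from a twist (by Frobenius, duality, or
both) which preserves the natural representation of $\Omega'$. By Schur's lemma
it changes the representation of $G$ by a character. This character is trivial
on $T_k$, since the eigenvalue $1$ has multiplicity greater than $n/2$.
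\end{proof}

The traces of $\Omega'$ generate $\IF_{q'}$, or $\IF_{q'^2}$ in the unitary case,
so that field lies in $F$.

Suppose now that the arithmetic monodromy of $\cW$ lies in $I$ and that
$\Omega'=\Omega$. Let $\delta:\pi_1(B)\to I/\Omega$ be the induced map. The group
$I/\Omega$ is abelian of order prime to $p$. A point $P\in B(\IQ)$ gives a
character $\delta_P$ of $\Gamma_\IQ$.

\begin{lem}\label{lem kill}
Let $J\subset I/\Omega$ be generated by the images of some elements $T_y$, with
each $y$ rational and each image of order two. If some $\delta_P$ takes values
in $J$, then $\Omega$ occurs regularly.
\end{lem}

\begin{proof}
Let $\mathbb T$ be the torus of units of the algebra of functions on $D$. Let
$\overline B\supset B$ be the space of all forms of degree $2h$ with no zero on
$D$. By \eqref{rank} and \eqref{big} we have $2h>d$. So restriction to $D$ is a
projection
$$\ev:\overline B\cong\mathbb T\times\IA^{2h+1-d}\to\mathbb T.$$
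At a general point of $\overline B\setminus B$ the curve $Y^2=P$ acquires one
node, near which $\cM$ is constant. Since $\cW$ is a summand of the cohomology of
this curve with coefficients in $\cM$, the local monodromy is that of a Dehn
twist, and is unipotent. So $\delta$ is unramified there. By purity $\delta$
extends to $\overline B$, and it therefore factors through
$\pi_1(\overline B)=\pi_1(\mathbb T)$.

A rational point $y\in D$ gives a factor $\mathbb G_m$ of $\mathbb T$, and the
geometric loop in this factor maps to the image of $T_y$. Suppose this image has
order two. Multiplying the $y$-coordinate of a rational point of $\mathbb T$ by
$a\in\IQ^*$ then multiplies its character by the character of $\IQ(\sqrt a)$,
taken with values in the group generated by that image. Every $J$-valued
character is a product of such characters. Starting from $\ev(P)$ we thus obtain
$w_0\in\mathbb T(\IQ)$ whose character is trivial.

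Let $N=|I/\Omega|$ and
$$B^\sharp=\{(P,w)\in B\times\mathbb T:\ \ev(P)=w_0w^N\}.$$
This is open in $\mathbb T\times\IA^{2h+1-d}$, so it is a rational variety. The
pullback of $\delta$ along $w\mapsto w_0w^N$ is geometrically trivial, and it is
trivial at $w=1$. So the arithmetic monodromy on $B^\sharp$ lies in $\Omega$. On
the other hand $B^\sharp\to B$ is geometrically a connected abelian cover, and
$\Omega$ is perfect, so the geometric monodromy on $B^\sharp$ contains $\Omega$.
We obtain a regular extension with group $\Omega$ of a rational function field
over $\IQ$, and hence one of $\IQ(t)$ \cite[\S16.2]{FJ}.
\end{proof}

It remains to choose $\cM$. For each $m\ge3$ there is a regular cyclic cover of
$\IP^1_\IQ$ of degree $m$ with $\varphi(m)$ branch points, all totally ramified
\cite[\S16.3]{FJ}. A general M\"obius transformation over $\IQ$ moves these
points off any given finite set.

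\begin{lem}\label{lem cov}
Let $\Gamma$ be generated by a cyclic normal subgroup $\la\zeta\ra$ of order
$m\ge3$ and an element $\tau\notin\la\zeta\ra$ of order $e\in\{2,4\}$. There is
a regular $\Gamma$-cover of $\IP^1_\IQ$ with $\varphi(m)+2$ branch points. At
$\varphi(m)$ of them the inertia group is $\la\zeta\ra$. At the other two it has
order dividing $e$ and is not contained in $\la\zeta\ra$. If $e=2$ these two
points may be taken to be $0$ and $\infty$.
\end{lem}

\begin{proof}
Consider the automorphism $z\mapsto-z$ if $e=2$, or $z\mapsto(1+z)/(1-z)$ if
$e=4$. Take a cyclic cover of the $z$-line in general position. The compositum of
its $e$ translates is a regular cover of the quotient line, with group
$\la\zeta\ra\wr\IZ/e$. Map this group onto $\Gamma$ by
$(a_0,\dots,a_{e-1})\mapsto\prod\tau^ia_i\tau^{-i}$, sending the generator of
$\IZ/e$ to $\tau$.
\end{proof}

From now on $\cE$ is the $p$-torsion, tensored with $F$, of the curve
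\begin{equation}\label{curve}
Y^2=(Z-x^2)(Z-1)(Z-4)(Z-c),\qquad c=9\text{ or }0.
\end{equation}
We take $c=9$ unless stated otherwise. The singular points of $\cE$, which we
call \emph{cusps}, are $\pm1,\pm2,\pm\sqrt c$, and at each the monodromy is a
transvection $u$. The geometric monodromy group is $\SL_2(p)$. Indeed this holds
over the $x^2$-line, where we have a twist of the Legendre family, and
$\SL_2(p)$ has no subgroup of index two.

Each $\cM$ below is the tensor product of $\cE$ with an absolutely irreducible
system which is unramified at some cusp. Its monodromy contains
$\SL_2(p)\otimes1$, so it is absolutely irreducible, as in Section 3.

\subsection*{Symplectic groups}
Take $m=q+1$, or $m=4$ if $q$ is prime. Let $\Gamma\subset\SL_2(q)$ be generated
by an element $\zeta$ of order $m$ and an element of order four inverting it.
Lemma \ref{lem cov} gives a rank two system $\cQ$ over $\IQ$ with trivial
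determinant. We place its branch points away from the cusps and $\infty$.

Let $\cM=\cE\otimes\cQ\otimes\kappa(R)$. Here $R\in\IQ[x]$ is square-free and
vanishes at $j\in\{0,1,2,3\}$ of the cusps, and at one new point if $j$ is odd.
Then
$$d_\cM=12+4(\varphi(m)+2)+0,\ 6,\ 4\text{ or }10,$$
so by \eqref{rank} we reach every even residue of $n$ modulo $8$. Also
$d\le\varphi(m)+9$. So \eqref{big} holds for $n\ge80q$, and for $n\ge90$ when
$m=4$.

By \eqref{cup} the arithmetic monodromy lies in $\Sp_n(q)$, so $\Omega'$ is
symplectic. Write $\zeta^{\pm1}$ also for the eigenvalues of $\zeta$. We may
choose $\zeta$ so that some $T_y$ has eigenvalues $-\zeta^{\pm1}$ and $1$, and
then Lemma \ref{lem GS} gives $q'\equiv\pm1$ modulo $m$. We note for later use:
\begin{equation}\label{sub}
\text{if }\IF_{q'}\subsetneq\IF_q\text{ then }q'+1<q-1.
\end{equation}
Hence $q'=q$, and the arithmetic and geometric monodromy groups are both
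$\Sp_n(q)$.

\subsection*{Unitary groups, and linear groups with $q>3$}
Take $m=q+1$ or $m=q-1$ respectively, so $m\ge4$. Let $\chi_1$ be the rank one
system over $F$ given by a cyclic cover of degree $m$ in general position. Put
$\chi=\chi_1\otimes\iota^*\chi_1^{-1}$, where $\iota(x)=-x$. Let
$$\cM=\cE\otimes\chi\otimes\kappa(R),\qquad R=1\text{ or }x^2-4,$$
allowing both values of $c$ in \eqref{curve}. Then $d_\cM-4\varphi(m)$ takes each
of the values $5,6,7,8$, so we reach every residue of $n$ modulo $4$. Also
$d\le2\varphi(m)+6$, so \eqref{big} holds. In the unitary case $\cM$ has a
skew-Hermitian pairing with values in $F(1)$, so by \eqref{cup} the arithmetic
monodromy lies in $\GU_n(q)$.

At a branch point of $\chi$, the eigenvalues of $T_y$ are $-\zeta,-\zeta$ and
$1$, with $\zeta$ of order $m$. By Lemma \ref{lem GS}, $\Omega'$ is either
$\SL_n(q')$ with $q'\equiv1$ modulo $m$, or $\SU_n(q')$ with $q'\equiv-1$ modulo
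$m$. In the linear case \eqref{sub} leaves only $\SL_n(q)$. In the unitary case
the possibilities are $\SU_n(q)$ and $\SL_n(q^2)$, and the latter is larger than
$\GU_n(q)$. So $\Omega'=\Omega$.

Here $\delta$ is the determinant. Choose $P\in B(\IQ)$ to be a polynomial in
$x^2$. Then $\iota^*(\cM\otimes\kappa(P))\cong(\cM\otimes\kappa(P))^\vee(1)$. By
\eqref{cup} the Galois module $\cW_P$ is self-dual, so $\delta_P$ takes values in
$\pm1$. At the rational cusp $y=1$ we have $\det T_y=-1$. Thus Lemma
\ref{lem kill} applies.

\subsection*{Orthogonal groups}
We first need a system $\cD_0$ over $\IQ$, on the $w$-line, with values in the
orthogonal group of a plane over $\IF_q$. Its monodromies at $0$ and $\infty$
should be reflections whose fixed vectors have norms in different square
classes. Its other monodromies should be rotations, at most $\varphi(m)+1$ in
number, and one of them should have order $m=q\pm1\ge4$.

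If $q>3$ choose $m=q\pm1\equiv2$ modulo $4$. The plane whose rotation group has
order $m$ has non-square determinant. Apply Lemma \ref{lem cov} to its orthogonal
group. If the two fixed vectors have norms in the same class, tensor with
$\kappa(w(w-w_0))$ for a general $w_0\in\IQ$. This replaces the fixed vector at
$0$ by a perpendicular one, and so changes its class. If $q=3$ use the splitting
field of $X^4-2X^2+w$, whose dihedral group of order eight acts on $\IF_3^2$
preserving the sum of two squares. It has three rational branch points, giving a
reflection in an axis, a reflection in a diagonal and a rotation of order $m=4$.
Move the first two points to $0$ and $\infty$.

Let $\psi\in\IQ(x)$ have degree four, with four simple zeros and four simple
poles, all in $\IQ$. We arrange that exactly $j$ of these eight points are cusps
$y_1,\dots,y_j$, where $j=3$ if $n$ is odd and $j=4$ if $n$ is even. We are free
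to make each $y_i$ a zero or a pole. Scale $\psi$ so that the remaining branch
points of $\cD_0$ each have four distinct preimages, none a cusp or $\infty$.
Then $\cD=\psi^*\cD_0$ is absolutely irreducible, as its monodromy contains a
reflection and a rotation of order $m$.

Let $y'$ be a zero or pole of $\psi$ which is not a cusp, $y''$ a cusp other than
the $y_i$, and $y'''$ a new rational point. Put
$\cM=\cE\otimes\cD\otimes\kappa(R)$, where $R$ is $1$ or a quadratic polynomial
vanishing at two of $y',y'',y'''$. By \eqref{cup} the arithmetic monodromy is
orthogonal. The local monodromies which occur are listed in Table \ref{tab2}.
There $f$ is a fixed vector of the reflection, and $c_y\in F^*$ depends only on
$\cE$ and the cusp $y$.

\begin{table}[h]
\begin{tabular}{|c|c|c|}\hline
$A_k$ & $\dim E_k$ & $\det S_k$ modulo squares\\ \hline\hline
$u\otimes\text{reflection}$ & $3$ & $c_y\la f,f\ra$\\ \hline
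$1\otimes\text{reflection}$ & $2$ & $1$\\ \hline
$u\otimes1$ & $2$ & determinant of the plane\\ \hline
$-u\otimes1$ & $4$ & $1$\\ \hline
$1\otimes(\text{rotation}\ne1)$ & $4$ & $1$\\ \hline
\end{tabular}
\vspace{0.2cm}
\caption{Local data in the orthogonal case.}\label{tab2}
\end{table}

To check the last column, note that a symplectic summand on which $A_k-1$ is
invertible contributes $\det(A_k-1)$, which in each case is a square. A summand
on which $A_k=u\otimes1$ contributes the determinant of $c_y$ times the form on
the second factor.

For $R=1$ we find $d_\cM\equiv28-j$ modulo $4$, and the other choices of $R$ add
$2$, $4$ and $6$. So we reach every residue of $n$ modulo $8$. Also
$d\le4\varphi(m)+16$, so \eqref{big} holds. By Lemma \ref{lem GS} and
\eqref{sub}, as in the symplectic case, $\Omega'$ is an orthogonal group with
$q'=q$. Its invariant form is unique up to a scalar, so $\Omega'=\Omega$.

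Changing $y_i$ from a zero to a pole changes the square class of $\det S_k$ at
$y_i$. It changes neither $d_\cM$ nor the classes at the other points. We use
this twice. First we give $T_{y_1}$ and $T_{y_2}$ different spinor norms. Both
have determinant $-1$, so they generate $I/\Omega\cong(\IZ/2)^2$ and Lemma
\ref{lem kill} applies. Secondly, if $n$ is even, the choice at $y_4$ gives
either value of the determinant of the form, by Lemma \ref{lem form}. So both
$\Omega_n^+(q)$ and $\Omega_n^-(q)$ occur.

\subsection*{Linear groups with $q=3$}
Repeat the last construction, taking $\cD_0$ from Lemma \ref{lem cov} for the
group $\IF_9^*\rtimes\mathrm{Gal}(\IF_9/\IF_3)\subset\GL_2(3)$. Its monodromies
at $0$ and $\infty$ are again reflections, and the others have no fixed vector,
so the drops are as before. We have $d\le28$, so \eqref{big} holds. Some $T_y$
has eigenvalues $-\zeta,-\zeta^3$ and $1$, with $\zeta$ of order $8$. This set is
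not stable under inversion, so $\Omega'=\SL_n(3)$. Finally $\det T_{y_1}=-1$
generates $I/\Omega$, and Lemma \ref{lem kill} applies. This completes the proof
of Theorem B.

\section{Conclusion/Outlook}

We have seen that the cyclotomic multiplier, which is the obstacle to realising
simple symplectic groups, may be removed on a system of rank four and stays
absent when the rank is changed. The quaternion group makes this possible for
all odd primes at once, and gives $\PSp_{2g}(p)$ for every $g\ge3$. Cyclic,
dihedral and dicyclic groups play the same role over larger fields, and give all
the classical groups of large rank in odd characteristic.

Several questions are left open.

\noindent
1) Does the double cover $\Sp_{2g}(p)$ occur for all odd $p$ when $g<45$? The
construction of Section 4 only determines $g_\ga$ up to sign.

\noindent
2) Does Theorem B hold for even $q$? Quadratic twists are trivial modulo two, so
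a different family is needed.

\noindent
3) For fixed $n$, do $\PSL_n(p)$ and $\mathrm{PSU}_n(p)$ occur for all $p$? Our
construction needs a character of order dividing $p\mp1$ which is not self-dual,
and no single order serves for all primes.

\end{document}
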